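\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Lang's conjecture for Drinfeld modular varieties]{On Lang's conjecture for Drinfeld modular varieties of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Drinfeld modular variety of rank $r\geq 2$ and principal level $\nn\in\FF_q[\theta]$ has finitely many points over every finitely generated extension of $\FF_q(\theta)$ if and only if $\deg\nn\geq 2$. These are also exactly the levels for which all of its subvarieties are of general type. Finiteness is deduced from an explicit height inequality. We further establish finiteness, at all large levels, for simple abelian $t$-modules of any given rank and dimension.
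\end{abstract}
\maketitle

\section{Introduction}

By Faltings' theorem, the modular curve $Y(N)$ has finitely many points over every number field precisely when $N\geq 7$. The conjectures of Lang \cite{Lan86} predict a similar behavior for the Siegel modular variety $\mathcal{A}_g(N)$ once $N$ is large in terms of $g$. The geometric half of this prediction is known: Brunebarbe \cite{Bru} showed that all subvarieties of $\mathcal{A}_g(N)$ are of general type for $N>12g$. The arithmetic half was studied, conditionally on Lang's conjectures, in \cite{UY10} and \cite{AV18}. For certain ball quotients, unconditional results were derived in \cite{DR15} from Faltings' theorem on subvarieties of abelian varieties.

The purpose of this paper is to prove both halves for Drinfeld modular varieties, in every rank and with the optimal level. Let $q$ be a power of a prime $p$, and put $A=\FF_q[\theta]$ and $K=\FF_q(\theta)$. For $r\geq2$ and a non-constant $\nn\in A$, let $Y^r(\nn)$ be the moduli space over $K$ of Drinfeld modules
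\[
\phi_\theta=\theta+g_1\tau+\dots+g_r\tau^r,\qquad g_r\neq0,
\]
together with a basis of the torsion module $\phi[\nn]$. It is a smooth affine variety of dimension $r-1$ \cite{Dri74}. Our first result is proved in \S4.3.

\begin{theorem}\label{T:1}
For every $q$ and every $r\geq 2$, the following are equivalent.
\begin{itemize}
\item[(i)] $\deg\nn\geq2$.
\item[(ii)] $Y^r(\nn)(L)$ is finite for every finitely generated extension $L$ of $K$.
\item[(iii)] For every algebraically closed field $k\supseteq K$, every irreducible closed subvariety of $Y^r(\nn)_k$ of positive dimension is of general type.
\end{itemize}
\end{theorem}

General type is meant in the birational sense, not in the logarithmic one (see \S4.3). We obtain (ii) and (iii) also for the moduli space $Y_1^r(\nn)$ of Drinfeld modules with a point of exact order $\nn$, provided that $\deg\nn\geq2r$ if $q\geq 3$ and $\deg\nn\geq 2r+2$ if $q=2$. Arbitrary coefficient rings are treated in Corollary \ref{C:general}.

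When $r=2$, Theorem \ref{T:1} follows from the genus formula for Drinfeld modular curves and Samuel's theorem \cite{Sam66}. Points on these curves have been studied extensively; see \cite{Poo97,CKK15,Sak} and the survey \cite{AHP}. In higher rank, the closest results known to us are the bounds for torsion in certain families due to Ingram \cite{Ing}, and for $\mathfrak p$-primary torsion in one-dimensional families due to Ishii \cite{Ish}. A bound for torsion, even a uniform one, concerns levels which are large in terms of $L$, whereas the level in (ii) is fixed and $L$ is arbitrary. The general theorems on Lang's conjecture over function fields (see \cite{GR18} and the survey \cite{Xie}) concern projective varieties with, for instance, an ample cotangent bundle or a finite map to an abelian variety. To our knowledge, neither (ii) nor (iii) was known for any level when $r\geq3$.

The finiteness is effective. For a finite extension $L/K$ with genus $\mathsf g_L$ and constant field $\FF_L$, set $\chi_L=[\FF_L:\FF_q](2\mathsf g_L-2)$ and
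\[
h(\phi)=\sum_v\deg(v)\max_{1\leq i\leq r}\frac{-\ord_v(g_i)}{q^i-1},
\]
where $v$ runs over the places of $L$ and degrees are taken over $\FF_q$. Thus $h(\phi)/[L:K]$ is the graded height of \cite{BPR21}. In \S4.2 we prove the following inequality of Vojta type.

\begin{theorem}\label{T:2}
Let $\deg\nn\geq2$ and $(q,r,\deg\nn)\neq(2,2,2)$. Let $L/K$ be finite and separable, and let $\phi$ be a Drinfeld module of rank $r\geq2$ over $L$ with $\phi[\nn]\subset L$. Then
\[
h(\phi)\leq 44\,\big(\chi_L+2[L:K]\deg\nn\big).
\]
\end{theorem}

The literal analogue of the Shafarevich conjecture fails for Drinfeld modules, since all the modules $\theta+g\tau+\tau^r$ with $g\in A$ have good reduction at every finite prime. Theorem \ref{T:1} provides a substitute.

\begin{corollary}\label{C:1}
Let $\deg\nn\geq2$ and let $L/K$ be finitely generated. Up to isomorphism over $L$, only finitely many Drinfeld modules of rank $r$ over $L$ have a given division field $L(\phi[\nn])$.
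\end{corollary}

Differentiating a rational point in order to bound its height is an idea going back to Manin and Grauert; see \cite{Sam66,Kim97} for characteristic $p$. In higher dimension the difficulty is that the derivative may be annihilated by the differential forms at one's disposal. We overcome it by expanding a derivation $\partial$, restricted to the torsion points $w$, in positive and negative powers of Frobenius:
\[
\partial w=\sum_{j\geq1}\beta_jw^{q^{-j}}+\sum_{i=0}^{r-1}\gamma_iw^{q^i}.
\]
We show that a term with $j$ large enough must occur (Proposition \ref{P:depth}), and that the last non-zero $\beta_j$, suitably normalized, is small at every place (Proposition \ref{P:small}). No compactification is needed. Our starting point was the work of Chen and Gezmi\c{s} \cite{CG} on the Serre derivatives $\partial g_i-(\partial g_r/g_r)g_i$ of the coefficient forms, and these expressions settle the most delicate case, namely $q=2$ and $\deg \nn=2$.

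Our last result concerns Anderson's abelian $t$-modules \cite{And86}, which play the role of abelian varieties. It is the analogue of the conjectural finiteness for $\mathcal{A}_g(N)$, and it is proved in \S5 by a different method.

\begin{theorem}\label{T:3}
For all $r,d\geq1$ there is an integer $e_0(r,d)$ with the following property. If $\deg\nn\geq e_0(r,d)$ and $L/K$ is finitely generated, then there are only finitely many isomorphism classes of simple abelian $t$-modules over $L$ of rank $r$ and dimension $d$ whose $\nn$-torsion points are all defined over $L$.
\end{theorem}

\begin{remark}
The level in Theorem \ref{T:1} is optimal, but we make no such claim for $e_0(r,d)$ or for $Y_1^r(\nn)$. The latter variety is rational when $\deg\nn\leq r$, and our arguments leave open the degrees between $r$ and the threshold given above.
\end{remark}

The paper is organized as follows. In \S2 we fix notation and recall heights. In \S3 we estimate torsion points at a single place. Theorem \ref{T:1}, Theorem \ref{T:2} and Corollary \ref{C:1} are proved in \S4, and Theorem \ref{T:3} in \S5.

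\section{Preliminaries and Background}

Throughout, $L$ is a field containing $K$, $\bar L$ is an algebraic closure, and $e=\deg\nn\geq 1$.

\subsection{Torsion pairs}
The ring $L[\tau]$, in which $\tau c=c^q\tau$, acts on $\bar L$ by $\FF_q$-linear polynomials. We often use \emph{interpolation}: if $V$ is an $n$-dimensional $\FF_q$-subspace of a field $L'$, then each $\FF_q$-linear map $V\to L'$ is given by a unique element of $L'[\tau]$ of degree less than $n$. Indeed, uniqueness follows by counting roots, and existence by counting dimensions.

A \emph{torsion pair} $(\phi,V)$ over $L$ consists of a Drinfeld module $\phi$ of rank $r\geq2$ over $L$ and an $A$-submodule $V\subseteq\phi[\nn]\cap L$. We write $n=\dim_{\FF_q}V$. The pairs isomorphic to $(\phi,V)$ are the $(c^{-1}\phi c,c^{-1}V)$ with $c\in L^\times$, and a pair is \emph{normalized} if $1\in V$. We call a pair \emph{admissible} in each of the following cases, and attach to it an integer $j_0$:
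\begin{itemize}
\item[(a)] $q\geq3$ and $n\geq2r$; here $j_0=1$.
\item[(b)] $q=2$ and $n\geq2r+2$; here $j_0=3$.
\item[(c)] $q=2$, $r\geq3$, $e=2$ and $V=\phi[\nn]$; here $j_0=2$.
\end{itemize}
A point of $Y^r(\nn)(L)$ gives a pair with $n=re$, which is admissible if $e\geq2$ and $(q,r,e)\neq(2,2,2)$. A point of $Y_1^r(\nn)(L)$ gives a pair with $n=e$. For an admissible pair we have $n>r$, so interpolation of $\phi_\theta:V\to V$ shows that
\begin{equation}\label{E:field}
\theta,g_1,\dots,g_r\in\FF_q(V).
\end{equation}

\subsection{Heights}
Suppose that $L$ is finitely generated. Fix a normal projective variety $\mathcal B$ over $\FF_q$, embedded in a projective space, with function field $L$. For each prime divisor $v$ of $\mathcal B$ put $\log|f|_v=-\deg(v)\ord_v(f)$. These absolute values satisfy the product formula. For $0\neq y\in L^n$ let $\|y\|_v=\max_i|y_i|_v$ and $h(y)=\sum_v\log\|y\|_v$, a non-negative integer. The height of $f\in L$ is that of $(1,f)$, and the height of a subspace $Y\subseteq L^n$ is that of its Pl\"ucker vector. We define $h(\phi)$ by the formula in \S1. The following facts are standard (cf. \cite[\S1.4, \S2.8]{BG06}).
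\begin{itemize}
\item[(H1)] Only finitely many elements of $L$, or subspaces of $L^n$, have height below a given bound.
\item[(H2)] We have $h(Y)\leq\sum h(y_i)$ for every basis $(y_i)$ of $Y$, and $Y$ has a basis of vectors of height at most $h(Y)$.
\item[(H3)] We have $h(Y\cap Y')\leq h(Y)+h(Y')$. If $T$ is an $n\times n$ matrix over $\FF_q$, the preimage $T^{-1}Y$ has height at most $h(Y)$.
\end{itemize}
Here (H1) holds because $\mathcal B$ has finitely many effective divisors of bounded degree. In (H2) one takes the reduced echelon basis. The second part of (H3) follows from the first, since coordinates defined over $\FF_q$ identify $T^{-1}Y$ with $\ker T\oplus(Y\cap\operatorname{im}T)$.

Let $Q$ be a power of $p$ and let $\partial:L\to L$ be $L^Q$-linear. Since $\cO_{\mathcal B}$ is finite over $\cO_{\mathcal B}^Q$, there are constants $C_v>0$, almost all equal to $1$, such that
\begin{equation}\label{E:Cv}
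|\partial f|_v\leq C_v\quad\text{whenever } |f|_v\leq1.
\end{equation}
If $L/K$ is finite and $\partial f=df/\eta$ for a differential $\eta\neq0$, we may take $\log C_v=\deg(v)\ord_v(\eta)$, and then $\sum_v\log C_v=\chi_L$.

\section{Torsion points over valued fields}

In this section we fix a non-archimedean absolute value $|\cdot|$ on $\bar L$. Let $V\subset L$ be an $\FF_q$-subspace of dimension $n$. The balls around $0$ in $V$ form a chain of subspaces. Hence $V$ has a basis $w_1,\dots,w_n$ such that the numbers $\rho_i=|w_i|$ satisfy $\rho_1\geq\dots\geq\rho_n$ and
\[
\Big|\sum c_iw_i\Big|=\max\{\rho_i: c_i\neq0\},\qquad 0\neq (c_i)\in\FF_q^n.
\]

\begin{lemma}\label{L:cheb}
Let $1\leq k\leq n$.
\begin{itemize}
\item[(i)] For $\psi=\sum_{i<k}c_i\tau^i\in\bar L[\tau]$, we have $\max_i|c_i|\rho_k^{q^i}\leq\max_{w\in V}|\psi(w)|$.
\item[(ii)] There is $\psi\in L[\tau]$ of degree less than $k$, with constant term $1$, such that $|\psi(w)|\leq\rho_k$ for all $w\in V$.
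\end{itemize}
\end{lemma}
\begin{proof}
For a subspace $U\subseteq V$, the polynomial $P_U(X)=X\prod_{0\neq u\in U}(1-X/u)$ is $\FF_q$-linear. For (i), take $U=\langle w_1,\dots,w_k\rangle$. Lagrange's formula reads
\[
\psi(X)=\sum_{u\in U}\psi(u)\frac{P_U(X)}{X-u}.
\]
For the Gauss norm of radius $\rho_k$, the polynomial $P_U$ has norm $\rho_k$ and each $X-u$ has norm at least $\rho_k$. This gives (i). For (ii), take $\psi=P_U$ with $U=\langle w_1,\dots,w_{k-1}\rangle$. Each $w\in V$ is congruent modulo $U$ to some $w'$ with $|w'|\leq\rho_k$, and $|P_U(w)|=|P_U(w')|\leq|w'|$.
\end{proof}

Now let $(\phi,V)$ be an admissible pair. Put $\Pi=\prod_{0\neq w\in V}w$, choose $\varpi\in\bar L$ with $\varpi^{q^n-1}=\Pi$, and set
\[
\lambda=\max_{1\leq i\leq r}\frac{\log|g_i|}{q^i-1},\qquad a_i=\log\rho_i+\lambda,\qquad \ell=\log|\varpi|+\lambda.
\]
The numbers $a_i$ and $\ell$ depend only on the isomorphism class of the pair, and $\ell$ will serve as a local height. Sorting the elements of $V$ by their first non-zero coordinate gives
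\begin{equation}\label{E:mean}
\ell=\frac{q-1}{q^n-1}\sum_{i=1}^nq^{n-i}a_i,
\end{equation}
so that $\ell$ is a weighted mean of the $a_i$. Finally let
\[
\Theta=\max(1,|\theta|),\qquad\kappa=\log\big(\Theta^{2e}/|\nn|\big).
\]
As $|\nn|\leq\Theta^e$, we have $\kappa\geq\log\Theta\geq0$.

\begin{lemma}\label{L:local}
We have $qa_r\leq a_1+\kappa$ and $a_n\geq-\kappa$.
\end{lemma}
\begin{proof}
After rescaling over $\bar L$ we may assume that $\lambda=0$, that is, $\max_i|g_i|=1$. The first inequality is clear if $a_r\leq0$. If $a_r>0$, we apply Lemma \ref{L:cheb}(i) to the space $\{w^q:w\in V\}$, with $k=r$ and $\psi=\sum_ig_i\tau^{i-1}$. It gives
\[
\rho_r^q\leq\max_i|g_i|\rho_r^{q^i}\leq\max_{w\in V}|\phi_\theta(w)-\theta w|\leq\Theta\rho_1,
\]
because $\phi_\theta(V)\subseteq V$.

For the second inequality, we must show that $|w|\geq|\nn|\Theta^{-2e}$ for $0\neq w\in V$. We may assume that $|w|\leq\Theta^{-e}$. For $|z|\leq1$ we have $|\phi_\theta(z)-\theta z|\leq|z|^2$. By induction on $i\leq e$, we obtain
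\[
|\phi_{\theta^i}(w)|\leq\Theta^i|w|\qquad\text{and}\qquad|\phi_{\theta^i}(w)-\theta^iw|\leq\Theta^{2i}|w|^2.
\]
Since $\phi_\nn(w)=0$, it follows that $|\nn w|\leq\Theta^{2e}|w|^2$.
\end{proof}

\begin{proposition}\label{P:local}
For $j_0\leq j\leq n-r$, we have
\[
a_r-q^{-j}a_{r+j}-(1-q^{-j})\ell\leq\kappa-\frac{\ell}{44}.
\]
\end{proposition}
\begin{proof}
By Lemma \ref{L:local}, all the numbers $a_i+\kappa$ are non-negative. Hence \eqref{E:mean} gives
\begin{equation}\label{E:lower}
\ell+\kappa\geq(1-q^{-1})(a_1+\kappa)+(q^{-1}-q^{-r})(a_r+\kappa)\geq0.
\end{equation}
Using $a_1+\kappa\geq qa_r$, we get $\ell+\kappa\geq ca_r$ with $c=q-1+q^{-1}-q^{-r}$. Therefore the expression to be estimated is at most
\[
\frac{\ell+\kappa}{c}+q^{-j}\kappa-(1-q^{-j})\ell=\kappa-\Big(1-q^{-j}-\frac1c\Big)(\ell+\kappa).
\]
In the cases (a), (b) and (c), the factor $1-q^{-j}-1/c$ is at least
\[
\frac23-\frac9{20}=\frac{13}{60},\qquad\frac78-\frac45=\frac3{40},\qquad\frac34-\frac8{11}=\frac1{44},
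\]
respectively. Since $\ell+\kappa\geq0$ and $\kappa\geq0$, the proposition follows.
\end{proof}

\section{Derivatives of torsion points}

\subsection{The depth of a derivation}
Let $(\phi,V)$ be a normalized admissible pair over $L$ and let $\partial:L\to\bar L$ be a derivation. Interpolating the $\FF_q$-linear map $w\mapsto(\partial w)^{q^{n-r}}$, we get a unique expansion
\begin{equation}\label{E:expansion}
\partial w=\sum_{j=1}^{n-r}\beta_j(\partial)\,w^{q^{-j}}+\sum_{i=0}^{r-1}\gamma_i(\partial)\,w^{q^i},\qquad w\in V,
\end{equation}
with coefficients in $\bar L$. They depend $\bar L$-linearly on $\partial$. The \emph{depth} of $\partial$ is the largest $j$ with $\beta_j(\partial)\neq0$, or $0$ if there is no such $j$. We put
\[
\omega_j=\varpi^{q^{-j}-1}\beta_j.
\]
If $\partial(L)\subseteq L$, then the interpolation takes place over $L$, and so
\begin{equation}\label{E:rational}
\beta_j(\partial)^{q^n}\in L\qquad\text{and}\qquad\omega_j(\partial)^{q^n(q^n-1)}\in L.
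\end{equation}

\begin{proposition}\label{P:depth}
Assume that $\partial$ does not vanish on $V$, and that $\partial(L)\subseteq L$ or $\partial\theta=0$. Then the depth of $\partial$ is at least $j_0$.
\end{proposition}
\begin{proof}
Let $j$ be the depth and put $\phi'=\partial\theta+\sum_i(\partial g_i)\tau^i$. Since $\partial$ kills $q$-th powers,
\begin{equation}\label{E:cocycle}
\partial(\phi_\theta(w))=\theta\,\partial w+\phi'(w).
\end{equation}
By \eqref{E:expansion}, we have $(\partial w)^{q^j}=\psi(w)$ on $V$ for some $\psi\in\bar L[\tau]$ of degree less than $r+j$. Thus
\[
R=\psi\phi_\theta-\theta^{q^j}\psi-\tau^j\phi'
\]
vanishes on $V$ and has degree less than $2r+j$.

Suppose that $2r+j\leq n$, so that $R=0$. If $j\geq1$, this is impossible, as the constant term of $R$ is $(\theta-\theta^{q^j})\beta_j(\partial)^{q^j}\neq0$. If $j=0$, then $\deg\phi'\leq r$ forces $\psi$ to be a scalar. This scalar is $\partial(1)=0$, so $\partial$ vanishes on $V$, contrary to our assumption. Hence $j\geq n-2r+1$, which settles the cases (a) and (b).

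In case (c) it remains to exclude $j=1$. Then $\deg R\leq2r$, so $R$ is a scalar multiple of $\phi_\nn$. Regard $\bar L[\tau]$ as an $\bar L[t]$-module, with $t$ acting as right multiplication by $\phi_\theta$. Then $R=(t-\theta^q)\psi-\tau\phi'$, and $\phi_\nn=\nn(t)\cdot1$ is congruent to the scalar $\nn(\theta^q)$ modulo $t-\theta^q$. Therefore $\tau\phi'$ differs by a scalar from $(t-\theta^q)\psi_1$ for some $\psi_1\in\bar L[\tau]$. Comparing degrees, we find $\psi_1=a+b\tau$. Comparing coefficients, with $g_{r+1}=0$, we obtain
\[
(\partial\theta)^q=ag_1,\qquad(\partial g_i)^q=ag_{i+1}+bg_i^q\quad(1\leq i\leq r).
\]
The equation for $i=r$ gives $b=E^q$, where $E=\partial g_r/g_r$. In terms of the Serre derivatives $\mathcal Dg_i=\partial g_i-Eg_i=g_r\partial(g_i/g_r)$ (cf. \cite[\S5.2]{CG}), the others become
\begin{equation}\label{E:serre}
(\partial\theta)^q=ag_1,\qquad(\mathcal Dg_i)^q=ag_{i+1}\quad(1\leq i\leq r-1).
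\end{equation}

If $a=0$, then $\phi'=E(\phi_\theta-\theta)$. By \eqref{E:cocycle}, the map $f(w)=\partial w-Ew$ then satisfies $f(\phi_\theta(w))=\theta f(w)$. Thus $\nn f(w)=f(\phi_\nn(w))=0$ on $V$, and $\partial$ has depth $0$, a contradiction. So $a\neq0$.

If $\partial\theta=0$, then \eqref{E:serre} gives successively $g_1=0,\dots,g_r=0$. If $\partial(L)\subseteq L$, then \eqref{E:serre} shows that $ag_i\in L^q$ for all $i$. Hence $g_{r-1}/g_r\in L^q$, so $\mathcal Dg_{r-1}=0$, and again $g_r=0$. Both conclusions are absurd.
\end{proof}

\begin{proposition}\label{P:small}
Let $|\cdot|$ be as in \S3, and suppose that $|\partial f|\leq C$ for all $f\in L$ with $|f|\leq1$. If $\partial$ has depth $j\geq j_0$, then
\[
\log|\omega_j(\partial)|\leq\log C+\kappa-\frac{\ell}{44}.
\]
\end{proposition}
\begin{proof}
Take $\psi=\sum_{i<r}c_i\tau^i$ as in Lemma \ref{L:cheb}(ii) with $k=r$. For $w\in V$, the element $f_w=\psi(w)/w_r$ of $L$ satisfies $|f_w|\leq1$. Since $c_0=1$, we have
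\[
\partial f_w=\frac{\partial w}{w_r}+\sum_{i<r}\partial\Big(\frac{c_i}{w_r}\Big)w^{q^i}.
\]
So $w\mapsto(\partial f_w)^{q^j}$ is given by an element of $\bar L[\tau]$ of degree less than $r+j$, whose constant term is $(\beta_j(\partial)/w_r)^{q^j}$. Lemma \ref{L:cheb}(i) with $k=r+j$ yields
\[
|\beta_j(\partial)|\leq C\rho_r\,\rho_{r+j}^{-q^{-j}}.
\]
Equivalently, $\log|\omega_j(\partial)|\leq\log C+a_r-q^{-j}a_{r+j}-(1-q^{-j})\ell$. We conclude by Proposition \ref{P:local}.
\end{proof}

\subsection{Proof of Theorem \ref{T:2}}
We prove a more general statement.

\begin{theorem}\label{T:height}
Let $L/K$ be finitely generated. For fixed $r$ and $\nn$, there are only finitely many normalized admissible pairs $(\phi,V)$ over $L$. If $L/K$ is finite and separable, then each of them satisfies
\[
h(\phi)\leq44\,\big(\chi_L+2e[L:K]\big).
\]
\end{theorem}
\begin{proof}
Fix finitely many derivations of $L$ whose common kernel is $L^p$, and constants $C_v$ for which all of them satisfy \eqref{E:Cv}. Let $(\phi,V)$ be a normalized admissible pair, and let $s$ be maximal with $V\subset L^{p^s}$. By \eqref{E:field}, the pair is defined over $L^{p^s}$ and $\theta\in L^{p^s}$. As $\theta$ is transcendental, $s$ is bounded in terms of $L$ alone.

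For one of our derivations $\partial_0$, the derivation $\partial$ of $L^{p^s}$ given by $\partial(f^{p^s})=(\partial_0f)^{p^s}$ does not vanish on $V$. It satisfies \eqref{E:Cv} with the constants $C_v^{p^s}$. We apply \S4.1 over the field $L^{p^s}$. By Proposition \ref{P:depth}, the depth $j$ of $\partial$ is at least $j_0$. By Proposition \ref{P:small}, for each $v$ and any extension of $|\cdot|_v$ to $\bar L$,
\[
\log|\omega_j(\partial)|_v\leq p^s\log C_v+\kappa_v-\frac{\ell_v}{44}.
\]
A power of $\omega_j(\partial)$ lies in $L^\times$ by \eqref{E:rational}, so the left hand sides sum to zero. The product formula for $\Pi$ and for $\nn$ gives $\sum_v\ell_v=h(\phi)$ and $\sum_v\kappa_v=2e\,h(\theta)$. Hence
\begin{equation}\label{E:main}
h(\phi)\leq44\Big(p^s\sum_v\log C_v+2e\,h(\theta)\Big).
\end{equation}
If $L/K$ is finite and separable, then $s=0$ and $h(\theta)=[L:K]$, and we may use the single derivation $df/\eta$ of \S2.2. This proves the stated inequality.

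By \eqref{E:lower}, we have $a_1\leq2\ell+\kappa$ at each place. Since $1\in V$, every $w\in V$ satisfies
\[
h(w)\leq\sum_v\log\rho_{1,v}=\sum_va_{1,v}-h(\phi)\leq h(\phi)+2e\,h(\theta).
\]
By \eqref{E:main} and (H1), there are finitely many possibilities for $V$. Finally, $\phi_\theta$ is determined by the map $V\to V$ which it induces.
\end{proof}

\subsection{Proof of Theorem \ref{T:1}}
Let $k$ be algebraically closed, let $Z$ be an irreducible variety over $k$ of dimension $m\geq1$, and put $L=k(Z)$. An element of $(\bigwedge^m\Omega_{L/k})^{\otimes b}$ is called \emph{regular} if it has no pole along any prime divisor of any normal model of $L$. We say that $Z$ is \emph{of general type} if, for some $b\geq1$, the ratios of the non-zero regular elements generate a field of transcendence degree $m$ over $k$ (cf. \cite{Luo87}). This avoids resolution of singularities, and it is the usual notion whenever $Z$ has a smooth projective model.

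\begin{theorem}\label{T:gt}
Suppose that $k\supseteq K$ and that there is a normalized admissible pair $(\phi,V)$ over $L=k(Z)$ with $L=k(V)$. Then $Z$ is of general type.
\end{theorem}
\begin{proof}
The $\bar L$-vector space $T=\Der_k(L,\bar L)$ has dimension $m$. Let $T_j$ be the subspace of derivations of depth at most $j$. A non-zero element of $T$ kills $\theta$ and does not vanish on $V$. Hence $T_{j_0-1}=0$ by Proposition \ref{P:depth}. Moreover $\beta_j$ embeds $T_j/T_{j-1}$ into $\bar L$. So the set $S=\{j\geq 1:T_j\neq T_{j-1}\}$ has $m$ elements, all of them at least $j_0$. Consider
\[
\xi=\bigwedge_{j\in S}\omega_j\in\bar L\otimes_L\textstyle\bigwedge^m\Omega_{L/k}.
\]
By \eqref{E:rational}, $\xi^{\otimes b}$ is defined over $L$ whenever $q^n(q^n-1)$ divides $b$.

Let $v$ be a prime divisor on a normal model, with local ring $\cO_v$. Extend its absolute value to $\bar L$, with valuation ring $\bar\cO$. As $k$ is perfect, $\Omega_{\cO_v/k}$ is free of rank $m$, and thus $\Der_k(\cO_v,\bar\cO)$ is a free $\bar\cO$-lattice in $T$. Finitely generated torsion free $\bar\cO$-modules are free, so this lattice has a basis $(\partial_j)_{j\in S}$ adapted to the flag $(T_j)$, meaning that $\partial_j$ has depth $j$. The matrix $(\omega_i(\partial_j))_{i,j\in S}$ is triangular with non-zero diagonal. In particular $\xi\neq0$.

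Since $v$ is trivial on $K$, we have $\kappa_v=0$, and $\ell_v\geq0$ by \eqref{E:lower}. Proposition \ref{P:small}, with $C=1$, gives
\[
\log\Big|\xi\Big(\bigwedge_{j\in S}\partial_j\Big)\Big|_v=\sum_{j\in S}\log|\omega_j(\partial_j)|_v\leq-\frac{m\,\ell_v}{44}.
\]
On the other hand, the functions $J_i=g_i^{q^n-1}\Pi^{q^i-1}\in L$ satisfy
\[
\log|J_i|_v\leq(q^i-1)(q^n-1)\ell_v.
\]
Fix a multiple $b\geq44q^{2n}$ of $q^n(q^n-1)$. Then $\xi^{\otimes b},J_1\xi^{\otimes b},\dots,J_r\xi^{\otimes b}$ are all regular.

It remains to see that $L$ is algebraic over $k(J_1,\dots,J_r)$. The $i$-th coefficient of $\varpi^{-1}\phi_\theta\varpi$ is a $(q^n-1)$-st root of $J_i$. Hence the torsion points $\varpi^{-1}w$, for $w\in V$, are algebraic over this field. Their ratios generate $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:1}]
If $e=1$, then any $r$-dimensional $\FF_q$-subspace $V$ is the $\nn$-torsion of a unique Drinfeld module, namely the one with $\phi_\nn=\nn P_V$. So $Y^r(\nn)$ is the complement of the $\FF_q$-rational hyperplanes in $\PP^{r-1}_K$, and both (ii) and (iii) fail.

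Let $e\geq2$ and $(q,r,e)\neq(2,2,2)$. A point of $Y^r(\nn)$ has a unique representative whose first basis vector is $1$, and its residue field is generated by the $g_i$ and the basis vectors. Thus (ii) follows from Theorem \ref{T:height}. Applying \eqref{E:field} and Theorem \ref{T:gt} to the generic point of a subvariety gives (iii). The same argument proves the statements about $Y_1^r(\nn)$ made in \S1.

Finally let $(q,r,e)=(2,2,2)$. The smooth completions of the geometric components of $Y^2(\nn)$ are Mumford curves at the infinite place, and the genus formula shows that their genus is
\[
1+\frac{16}{3}\prod_{\mathfrak p\mid\nn}\big(1-4^{-\deg\mathfrak p}\big)\in\{4,5,6\}
\]
(see \cite[Ch.~V, VII]{Gek86}). This gives (iii). Having totally degenerate stable reduction, these curves cannot be defined over $\bar\FF_q$. By Samuel's theorem \cite{Sam66}, a curve of genus at least two with this property has finitely many points over any finitely generated field of definition. This gives (ii).
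\end{proof}

\begin{proof}[Proof of Corollary \ref{C:1}]
Let $L'$ be the given division field, a finite Galois extension of $L$. By Theorem \ref{T:1}, the modules in question lie in finitely many isomorphism classes over $L'$. The forms of $\phi$ over $L$ within one class are classified by $H^1(\mathrm{Gal}(L'/L),\mathrm{Aut}_{L'}(\phi))$. This set is finite because both groups are.
\end{proof}

\begin{corollary}\label{C:general}
Let $\mathbf A$ be the ring of elements of a global function field over $\FF_q$ which are regular away from a fixed place. Let $\theta\in\mathbf A$ be non-constant, and let $\mathfrak N\subset\mathbf A$ be a non-zero ideal with $\dim_{\FF_q}\mathbf A/\mathfrak N>2\dim_{\FF_q}\mathbf A/\theta\mathbf A$. Then the moduli space of Drinfeld $\mathbf A$-modules of rank $r\geq2$ with full level $\mathfrak N$ structure has finitely many points over every finitely generated extension of the fraction field of $\mathbf A$.
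\end{corollary}
\begin{proof}
Put $b=\dim_{\FF_q}\mathbf A/\theta\mathbf A$. The restriction of $\phi$ to $\FF_q[\theta]$ has rank $rb$, and $V=\phi[\mathfrak N]$ has dimension at least $2rb+2$. So Theorem \ref{T:height} applies. The restriction determines $\phi$, because in generic characteristic an element of $L[\tau]$ commuting with $\phi_\theta$ is determined by its constant term.
\end{proof}

\section{Abelian $t$-modules}

In this section $L/K$ is finitely generated, and we prove Theorem \ref{T:3}. The main tool is a Cartier operator, which divides heights by $q$ up to a controlled error. Anderson \cite{And00} used the contracting property of such operators to study $L$-functions. Lemma \ref{L:fixed} below is an explicit instance of the stabilization of their images (cf. \cite{BB11}).

\subsection{The Cartier operator}
A \emph{$t$-module} $G$ of dimension $d$ over $L$ is the group $\mathbb G_a^d$ with an action of $\FF_q[t]$ given by a matrix $\phi_t$ over $L[\tau]$ whose constant term differs from $\theta$ by a nilpotent matrix. Its \emph{motive} is $M=L[\tau]^{1\times d}$, with $t$ acting as right multiplication by $\phi_t$. The motive determines $G$. One calls $G$ \emph{abelian of rank $r$} if $M$ is free of rank $r$ over $L[t]$. We call such a $G$ \emph{simple} if $\cM=M\otimes_{L[t]}L(t)$ has no $\tau$-stable $L(t)$-subspace other than $0$ and $\cM$.

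Let $G$ be simple and abelian. For $f\in L(t)$, let $f^{(m)}$ be obtained by raising the coefficients to the power $q^m$. For an $L$-subspace $U\subseteq\cM$, we write $\tau U$ for the $L$-span of its image. The quotient $M/\tau M$ has dimension $d$ and is killed by $(t-\theta)^d$. So in a basis of $M$, the matrix of $\tau$ has determinant $c(t-\theta)^d$ with $c\in L^\times$. A change of basis with determinant $P$ multiplies this by $P^{(1)}/P$. In particular, the determinant has degree $d$ in every basis of $\cM$.

Fix a $p$-basis $z$ of $L$. The monomials $z^\nu$ with $0\leq\nu_i<q^m$ form a basis of $L$ over $L^{q^m}$. Since the matrix of $\tau$ is invertible over $L(t)$, every $y\in\cM$ can be written uniquely as
\[
y=\sum_\nu z^\nu\tau^m(y_\nu),\qquad y_\nu\in\cM.
\]
For an $L$-subspace $U$, let $\cC^mU$ be the span of all the $y_\nu$ with $y\in U$. It is the smallest subspace satisfying $U\subseteq\tau^m(\cC^mU)$. Consequently $\cC^m$ is the $m$-th iterate of $\cC=\cC^1$, it commutes with sums, and $\cC(f^{(1)}U)=f\,\cC U$. We define $\cC^m$ on subspaces of $L^n$ in the same way, replacing $\tau$ by the coordinatewise $q$-th power map $F$.

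\begin{lemma}\label{L:contract}
There is a constant $C$, depending only on $L$ and $m$, such that if $Y\subseteq L^n$ is spanned by vectors of height at most $H$, then
\[
h(\cC^mY)\leq q^{-m}\dim(\cC^mY)\,(H+C).
\]
\end{lemma}
\begin{proof}
This is the classical Wronskian argument. The hyperderivatives $\partial_\nu$ with respect to $z$, for $0\leq\nu_i<q^m$, form an $L$-basis of the space of $L^{q^m}$-linear endomorphisms of $L$. Choose constants $C_v\geq 1$ for which all of them satisfy \eqref{E:Cv}. The span of $F^m(\cC^mY)$ has height $q^mh(\cC^mY)$, and it is generated by the $\partial_\nu y$, where $y$ runs over the given vectors. Select a basis among these generators greedily, in order of increasing $\sum\nu_i$, and let $\Xi$ be its exterior product.

By the Leibniz rule, replacing each $y$ by a multiple $c_yy$ multiplies $\Xi$ by the product of the corresponding $c_y$, one factor for each basis vector. At a given $v$ we may choose the $c_y$ so that $\|c_yy\|_v=1$. Thus $\|\Xi\|_v\leq\prod (C_v\|y\|_v)$, the product being taken over the selected basis vectors $\partial_\nu y$. Taking logarithms and summing over $v$ proves the lemma.
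\end{proof}

Write $\theta=\alpha^{q^s}$ with $\alpha\in L\setminus L^q$. We put
\[
\delta=(t-\alpha)^d,\qquad\delta_m=\delta\,\delta^{(1)}\cdots\delta^{(m-1)},\qquad\Lambda U=\cC(\delta U).
\]
Then $\Lambda^mU=\cC^m(\delta_mU)$, and $\Lambda$ commutes with sums and with multiplication by $t$.

\begin{lemma}\label{L:fixed}
There are an $L[t]$-lattice $N\subset\cM$ and a monic polynomial $D\in L[t]$ of degree $(r-1)d$ with the following properties.
\begin{itemize}
\item[(i)] $\Lambda N=N$, and $N$ is stable under $\varphi=D\tau$.
\item[(ii)] $N$ and $M$ have the same localization at each prime dividing $\nn(t)$, and $M=\sum_{i\geq0}\tau^i(\delta_sN)$.
\item[(iii)] $D$ belongs to a finite set depending only on $L$, $r$ and $d$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $N_0=\delta_s^{-1}M$. Since $\delta\,\delta_s^{(1)}=(t-\theta)^d\delta_s$ and $(t-\theta)^dM\subseteq\tau M$, we have $\delta N_0\subseteq\tau N_0$. Hence the $L[t]$-modules $N_m=\Lambda^mN_0$ decrease.

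Write $\delta_m=\sum z^\nu u_\nu^{(m)}$ with $u_\nu\in L[t]$, and let $u$ be the monic greatest common divisor of the $u_\nu$. For $y\in M$ we have $\delta_m\tau^m(y)=\sum z^\nu\tau^m(u_\nu y)$, and therefore $uM\subseteq N_m$. As $u^{(m)}$ divides $\delta_m$, the roots of $u$ are among the $\alpha^{1/q^j}$ with $j\geq1$, and have multiplicity at most $d$. The element $\alpha^{1/q^j}$ is purely inseparable of degree greater than $q^{j-1}$ over $L$, so it can be a root only if $q^{j-1}<d$. Thus all the polynomials $u$ divide a single non-zero $f\in L[t]$, depending only on $L$ and $d$, whose roots are of this form. It follows that the chain $(N_m)$ stabilizes at a lattice $N$ with
\begin{equation}\label{E:sandwich}
\Lambda N=N,\qquad fM\subseteq N\subseteq\delta_s^{-1}M.
\end{equation}

All roots of $f\delta_s$ have the form $\theta^{1/q^j}$ with $j\geq1$. This gives the first part of (ii). The sum in (ii) lies in $M$. It contains $f\delta_sM$, as well as $(f\delta_s)^{(i)}\prod_{l=0}^{i-1}(t-\theta^{q^l})^dM$ for every $i$. For large $i$ these two polynomial factors are coprime, so the sum equals $M$.

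Let $\Phi$ be the matrix of $\tau$ in a basis of $N$. Since $\delta N\subseteq\tau N$, the matrix $\Psi=\delta\Phi^{-1}$ has entries in $L[t]$. Let $D$ be the monic multiple of $\det\Psi$ by an element of $L^\times$. It has degree $(r-1)d$, and $D\Phi=\delta D\Psi^{-1}$ has entries in $L[t]$. This proves (i). By \eqref{E:sandwich}, the determinant of a basis of $N$ with respect to a basis of $M$ lies in a fixed finite set up to $L^\times$, which gives (iii).
\end{proof}

\subsection{Lattices at infinity}
Let $\cO_\infty\subset L(t)$ be the local ring at $t=\infty$. An $\cO_\infty$-lattice $\cL\subset\cM$ is called \emph{good} if $\tau\cL\subseteq t^d\cL$, or equivalently if $\varphi\cL\subseteq t^{rd}\cL$. Together with $N$, it defines a vector bundle $\cE$ on $\PP^1_L$ with $H^0(\cE(k))=N\cap t^k\cL$. Write $\cE\cong\bigoplus\cO(b_i)$ with $b_1\leq\dots\leq b_r$. We call a good lattice \emph{reduced} if $b_1=0$. This can always be arranged by multiplying by a power of $t$.

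\begin{lemma}\label{L:infinity}
The following statements hold.
\begin{itemize}
\item[(i)] Good lattices exist, and each of them satisfies $\Lambda\cL\subseteq t^{rd}\cL$.
\item[(ii)] For a reduced lattice, $b_r\leq(r-1)rd$.
\item[(iii)] For any lattice $\cL_1$, the lattice $\sum_{i=0}^{r-1}(t^{-rd}\varphi)^i\cL_1$ is good.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Let $M_k\subset M$ consist of the elements of degree less than $k$ in $\tau$. For large $k$, the module $\cL=\cO_\infty M_k$ is a lattice and $(t-\theta)^dM_1\subseteq\tau M_k$. Since $M_k=M_1+\tau M_{k-1}$, we get $\cL\subseteq\tau\cL$. The quotient has length $d$, the degree of the determinant of $\tau$. So $\cL$ is good. For any good lattice, $t^d\cL/\tau\cL$ has length $(r-1)d$. Hence $\delta\cL=t^d\cL\subseteq\tau(t^{rd}\cL)$.

(ii) Choose a basis $(y_i)$ of $N$ such that $(t^{b_i}y_i)$ is a basis of $\cL$. The coefficient of $y_l$ in $\varphi(y_i)$ is a polynomial of degree at most $rd+b_l-b_i$. If $b_{i+1}-b_i>rd$, then $y_{i+1},\dots,y_r$ span a $\tau$-stable subspace of $\cM$. This contradicts simplicity.

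(iii) We follow Zink \cite{Zin01}. The sum $\cL_2$ taken over all $i\geq0$ is contained in any good lattice containing $\cL_1$. So it is a lattice, and it is good. In the $r$-dimensional space $\cL_2/t^{-1}\cL_2$, the images of the partial sums form an increasing exhaustive chain, which is constant as soon as two consecutive terms agree. The first $r$ summands therefore generate this space, and Nakayama's lemma applies.
\end{proof}

\subsection{Proof of Theorem \ref{T:3}}
Assume that all $\nn$-torsion points of $G$ are defined over $L$. Evaluation identifies $M/\nn(t)M$ with $\Hom_{\FF_q}(G[\nn],L)$ \cite[\S1.8]{And86}. A basis of $G[\nn]$ over $\FF_q$ thus gives a map $\pi:M\to L^{re}$, under which $\tau$ corresponds to $F$ and $t$ corresponds to a matrix over $\FF_q$. The map extends to the localization of $M$ at $\nn(t)$. By Lemma \ref{L:fixed}(ii), it is defined on $N$, where its kernel is $\nn(t)N$. For any good lattice,
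\begin{equation}\label{E:inj}
\pi\text{ is injective on }N\cap t^k\cL\text{ if }b_r+k<e.
\end{equation}

Choose a reduced lattice $\cL$ for which the space $W=N\cap\cL$ makes
\[
H=h(\pi W)
\]
as small as possible. We bound $H$ by constructing a second reduced lattice. Let $m\geq r$ be an integer, to be fixed below. Constants implied by $O(\cdot)$ depend only on $r$ and $d$. The letter $C$ denotes constants which may also depend on $L$, $\nn$ and $m$, but not on $G$.

\smallskip\noindent\emph{Step 1: contraction.}
Put $U=\Lambda^mW$. Since $W$ generates $N$ over $L[t]$ and $\Lambda N=N$, the space $U$ generates $N$ as well. By Lemma \ref{L:infinity}(i) and (ii), we have $U\subseteq N\cap t^{mrd}\cL$ and $\dim U=O(m)$. Moreover $\pi U=\cC^m(\delta_m\pi W)$. Multiplication by a polynomial in $t$ raises the height of a vector by at most the height of the coefficient vector of the polynomial. So (H2) and Lemma \ref{L:contract} give
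\[
h(\pi U)\leq O(m)\,q^{-m}H+C.
\]

\smallskip\noindent\emph{Step 2: a new lattice.}
Put
\[
U'=U+\sum_{i=0}^{r-1}t^{rd(r-1-i)}\varphi^iU\subset N,\qquad\cL'=\cO_\infty U'.
\]
By Lemma \ref{L:infinity}(iii), $\cL'$ is good, and it lies in $t^{rd(m+r-1)}\cL$. The associated bundle $\cE'\cong\bigoplus\cO(b_i')$ is generated by its sections in $U'$, and has degree $b=O(m)$. In particular $0\leq b_i'\leq b$.

The kernel of $U'\otimes\cO\to\cE'$ is a sum of line bundles whose degrees are non-positive and add up to $-b$. Its twist by $\cO(b)$ therefore has no first cohomology, and so
\[
U'':=N\cap t^b\cL'=U'+tU'+\dots+t^bU'.
\]
This space has dimension $O(m)$. Since $\pi\varphi=DF\pi$, Step 1, Lemma \ref{L:fixed}(iii) and (H2) show that
\[
h(\pi U'')\leq O(m^2)\,q^{r-m}H+C.
\]

\smallskip\noindent\emph{Step 3: the height bound.}
The lattice $t^{-b_1'}\cL'$ is reduced. Let $W'$ be its intersection with $N$, and put $k=b+b_1'\leq2b$. We claim that if $e>2b+1$, then
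\[
\pi W'=\{x\in L^{re}: t^ix\in\pi U''\text{ for }0\leq i\leq k\}.
\]
The inclusion of the left hand side in the right is clear. Conversely, suppose that $t^ix=\pi(y_i)$ with $y_i\in U''$. Applying \eqref{E:inj} to $N\cap t^{b+1}\cL'$ gives $ty_i=y_{i+1}$. Hence $t^ky_0\in t^b\cL'$, that is, $y_0\in W'$. This proves the claim.

By (H3) and the minimality of $H$, we obtain
\[
H\leq h(\pi W')\leq(k+1)\,h(\pi U'')\leq c_1m^32^{r-m}H+C,
\]
where $c_1$ depends only on $r$ and $d$. Fix $m$ with $c_1m^32^{r-m}\leq1/2$. Then $b$ is bounded in terms of $r$ and $d$, and we choose $e_0(r,d)$ larger than both $2b+1$ and $r^2d$. For $e\geq e_0(r,d)$, we conclude that $H\leq2C$.

\smallskip\noindent\emph{Step 4: finiteness.}
By (H1) and Lemma \ref{L:fixed}(iii), there are finitely many possibilities for the pair $(\pi W,D)$. It remains to show that this pair determines $G$.

In the notation of the proof of Lemma \ref{L:infinity}(ii), $W$ has the basis $t^ly_i$ with $0\leq l\leq b_i$. Hence $N$ is the quotient of $L[t]\otimes_LW$ by relations of degree at most one in $t$, and
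\[
\varphi W\subseteq N\cap t^{rd}\cL=W+tW+\dots+t^{rd}W.
\]
By \eqref{E:inj} and Lemma \ref{L:infinity}(ii), $\pi$ is injective on the space on the right. So both the relations and the map $\varphi$ can be read off from $\pi W$ and the operator $DF$. This determines $N$ and the action of $\tau$ on $\cM$. By Lemma \ref{L:fixed}(ii), these determine $M$, and hence $G$. \qed

\end{document}
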